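\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Si}{\Sigma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Ergodic Components of the Space of Surface Group Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Si$ be a closed oriented surface of genus $g\ge3$. The connected components of its $\PSL$ character variety are indexed by the Euler number $e$, where $|e|\le 2g-2$. Goldman conjectured that the mapping class group acts ergodically on each component with $|e|<2g-2$. We prove this for $|e|\le g-2$. The main step answers a question of Bowditch for faithful representations in this range: each of them sends some simple closed curve to an element that is not hyperbolic.
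\end{abstract}

\maketitle

\section{Introduction}

Let $\Si$ be a closed oriented surface of genus $g\ge2$. If $G$ is a compact, connected, semisimple Lie group, the connected components of $\mathrm{Hom}(\pi_1(\Si),G)/G$ are indexed by $\pi_1(G)$ \cite{Li}. Ho and Liu \cite{HL} gave a short proof and extended the count to nonorientable surfaces. These components also have a dynamical meaning: by Goldman \cite{Go2} and Pickrell and Xia \cite{PX}, the mapping class group $\mathrm{Mod}(\Si)$ acts ergodically on each of them.

The counting problem goes back to Goldman \cite{Go1}, who showed that for $G=\PSL$ the components are indexed by the Euler number $e$, with $|e|\le2g-2$. Let $M_e$ be the space of conjugacy classes of Zariski dense representations with Euler number $e$, equipped with its symplectic measure. The spaces $M_{\pm(2g-2)}$ are Teichm\"uller spaces, on which $\mathrm{Mod}(\Si)$ acts properly. Goldman conjectured that the action on every other $M_e$ is ergodic \cite{Go4}. Bowditch \cite[Question C]{Bo} asked whether every non-elementary, non-Fuchsian representation sends a simple closed curve to a non-hyperbolic element. Here and below, simple closed curves are essential. March\'e and Wolff settled both problems in genus two, where $M_0$ has two ergodic components \cite{MW1,MW2}, and they proved the following.

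\begin{thm}[{\cite[Theorem 1.6]{MW1}}]\label{mw}
Let $|e|<2g-2$ and $(g,e)\ne(2,0)$. Then $\mathrm{Mod}(\Si)$ acts ergodically on the set of classes in $M_e$ that send some simple closed curve to a non-hyperbolic element.
\end{thm}

For $g\ge3$, Wan \cite{Wa} has recently obtained ergodicity on components of small nonzero Euler number. Souto announced the case $e=0$, but to our knowledge no proof has been published. Bobb, Farre and Smillie \cite{BFS} found elliptic separating curves for representations close to solvable ones. For punctured surfaces Bowditch's question has a negative answer \cite{Ya}; see also \cite{JR}.

We prove the following two theorems. The first overlaps with the results of Wan and Souto, and its proof uses neither.

\begin{thm}\label{ergodic}
Let $g\ge3$ and $|e|\le g-2$. Then $\mathrm{Mod}(\Si)$ acts ergodically on $M_e$.
\end{thm}

\begin{thm}\label{bowditch}
Let $g\ge2$. Every faithful representation $\pi_1(\Si)\to\PSL$ with Euler number $|e|\le g-2$ sends some simple closed curve to a non-hyperbolic element.
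\end{thm}

Theorem \ref{ergodic} covers $2g-3$ of the $4g-5$ components in Goldman's conjecture. We will use two known facts.

\begin{fact}[\cite{DK}]\label{faithful}
Faithful representations are dense in $\mathrm{Hom}(\pi_1(\Si),\PSL)$.
\end{fact}

\begin{fact}[{\cite[Section 5]{Go3}}]\label{torus}
If a representation of the group $\langle a,b\rangle$ of a one-holed torus satisfies $2<\tr[a,b]<18$, then it sends some simple closed curve to a non-hyperbolic element.
\end{fact}

By Fact \ref{faithful}, the classes that kill a given nontrivial element form a nowhere dense analytic subset of $M_e$. So almost every class is faithful, and Theorem \ref{ergodic} follows from Theorems \ref{mw} and \ref{bowditch}.

To prove Theorem \ref{bowditch} we minimize the area of equivariant maps to $\HH$. A minimizing sequence degenerates into branched hyperbolic surfaces, of either orientation, and collapsed pairs of pants. If all simple closed curves are hyperbolic, we show that only one orientation occurs, and that there are few branch points and few collapsed pants. This forces $|e|$ to be large. The method of minimizing energy over Teichm\"uller space goes back to Schoen and Yau \cite{SY}, and its use to look for branched hyperbolic structures was announced by Deroin and Tholozan. Moving branch points is a standard technique \cite{Ta,CDF}. Our bound on their number adapts an argument of Diaz \cite{Di} and Looijenga \cite{Lo}.

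Section \ref{small} studies subsurfaces with nearly trivial holonomy, and Section \ref{degen} constructs the degenerations. Section \ref{push} contains the deformation that rules out opposite orientations. Theorem \ref{bowditch} is proved in Section \ref{proof}, and Section \ref{rest} discusses the Euler numbers that we do not reach. The adaptation of Diaz's bound is in Appendix \ref{diaz}.

\section{Small subsurfaces}\label{small}

Until the end of Section \ref{proof}, $\rho$ is a faithful representation that sends every simple closed curve to a hyperbolic element. We must show that $|e|\ge g-1$. By faithfulness, the images of two noncommuting elements have no common fixed point on $\partial\HH$.

We consider sequences $\rho_n=\rho\circ\varphi_n$, where $\varphi_n$ is induced by an orientation preserving diffeomorphism, and we pass to subsequences without comment. Implied constants do not depend on $n$. We write $\ell(c)$ for the translation length of $\rho_n(c)$.

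A \emph{subsurface} is a component, of negative Euler characteristic, of $\Si$ cut along disjoint simple closed curves. To \emph{re-mark} a subsurface $S$ is to compose $\varphi_n$ with diffeomorphisms supported in $S$. We say that $\rho_n$ \emph{converges on $S$} if suitable conjugates of its restrictions to $\pi_1(S)$ converge. We call $S$ \emph{small} if they converge to the trivial representation.

Writing an isometry as a matrix \emph{at $x$} means using coordinates in which $x=i$. We use three elementary estimates.
\begin{itemize}
\item A non-elliptic isometry that moves $x$ by $r\le1$ is $I+O(r)$ at $x$.
\item If it is $I+O(r)$ at $x$, then it is $I+O(re^D)$ at points within distance $D$ of $x$.
\item An element of translation length $\ell$ moves the points at distance $D$ from its axis by an amount comparable to $\ell e^D$, as long as either quantity is bounded.
\end{itemize}

\begin{lem}\label{margulis}
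No four-holed sphere is small. No small pair of pants has two of its boundary curves glued to each other.
\end{lem}

\begin{proof}
In the second case we would have a one-holed torus with $\tr[a,b]\to2$. Its boundary is hyperbolic, so $\tr[a,b]>2$, and Fact \ref{torus} gives a contradiction.

Suppose that a four-holed sphere is small. Let $a,a',b,b'$ be the images of its boundary loops, lifted to matrices tending to $I$, with $aa'bb'=I$. Put $aa'=\exp H$, so that $H\to0$ and $H$ has eigenvalues $\pm\ell/2$ with $\ell>0$. For integers $u$, the number
\[
t(u)=\tr\big(a\exp(uH)\,b\exp(-uH)\big)=A+Pe^{\ell u}+Qe^{-\ell u}
\]
is the trace of a simple closed curve, and the same holds with $b'$ in place of $b$. In an eigenbasis of $H$ we have $P=a_{21}b_{12}$, which is nonzero by faithfulness. Since $b'=b^{-1}\exp(-H)$, replacing $b$ by $b'$ changes the sign of $P$. So we may assume that $t(u)\to-\infty$ as $u\to\infty$.

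As $n\to\infty$ we have $t(0)\to2$, while $t'(0)$, $t''(0)$ and $\ell$ tend to $0$. From $t''=\ell^2(t-A)$ we get
\[
t'(u)^2=t'(0)^2+2t''(0)\big(t(u)-t(0)\big)+\ell^2\big(t(u)-t(0)\big)^2 .
\]
Hence $t'=o(1)$ wherever $|t|\le3$. For large $n$ there is therefore an integer $u$ with $|t(u)|<2$, a contradiction.
\end{proof}

Let $c$ be a boundary curve of a pair of pants $Z$, with $\ell(c)\to0$. We say that $c$ \emph{dominates} $Z$ if two boundary loops generating $\pi_1(Z)$ move some point $x_n$ by $O(\ell(c))$. Then $x_n$ is at bounded distance from the axis of $c$, so we may take it on the axis.

\begin{lem}\label{dominate}
\textup{(a)} A small pair of pants is dominated by a boundary curve of greatest translation length.

\textup{(b)} If $c$ dominates $Z$, then no small pair of pants lies on the other side of $c$.
\end{lem}

\begin{proof}
(a) Let $c_1c_2c_3=1$ be the boundary loops, and let $\mu_n$ be the infimum over $x\in\HH$ of their largest displacement at $x$. Then $0<\mu_n\to0$. Choose $x_n$ where this displacement is at most $2\mu_n$. At $x_n$, the matrices $\mu_n^{-1}\log\rho_n(c_i)$ converge to elements $Y_i\in\mathfrak{sl}(2,\R)$. These have sum zero, are not all zero, and are not elliptic.

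If all were nilpotent, they would be proportional. Moving $x_n$ a fixed distance towards their common fixed point would then make the displacement less than $\mu_n$. So some $Y_i$ is hyperbolic, and $\mu_n=O(\ell(c_i))$.

(b) Suppose that $Z'$ is such a pair of pants. By Lemma \ref{margulis} it is not $Z$. Its generators tend to $I$ at a point $y_n$, at distance $D_n$ from the axis of $c$, so $\ell(c)e^{D_n}\to0$. After Dehn twists along $c$, the point $x_n$ is within $\ell(c)$ of the projection of $y_n$ to the axis. The generators of $Z$ are then $I+O(\ell(c)e^{D_n})$ at $y_n$. So $Z\cup_cZ'$ is a small four-holed sphere, contradicting Lemma \ref{margulis}.
\end{proof}

\begin{lem}\label{absorb}
Let $c$ be a boundary curve of greatest translation length of a small pair of pants $Z$, and let $S$ be a subsurface on the other side of $c$. Suppose that $\rho_n$ converges on $S$ and that $\rho_n(c)$ tends to a nontrivial parabolic element. Then, after Dehn twists along $c$, the sequence converges on $S\cup_cZ$, and the limit is trivial on one of the other two boundary curves of $Z$.
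\end{lem}

\begin{proof}
Put $\ell=\ell(c)$ and write $c=m_1m_2$ in $\pi_1(Z)$. Let $y_n$ be a point at which the restrictions to $S$ converge. Its distance $D_n$ from the axis of $c$ satisfies $\ell e^{D_n}\asymp1$. Choose upper half plane coordinates in which $\rho_n(c)z=e^\ell z$ and $|y_n|=1$. After a reflection we may assume $y_n\to1$. As a vector field,
\[
\log\rho_n(m_1)=\ell\,(\beta z^2+\alpha z+\gamma)\,\partial_z ,
\]
and $\beta\ne0$ by faithfulness. Dehn twists replace $(\beta,\gamma)$ by $(u\beta,\gamma/u)$, for any $u\in e^{\ell\Z}$.

By Lemma \ref{dominate}(a), some twist makes all three coefficients bounded. So we may assume $\alpha\to\alpha_0$ and $\beta\gamma\to\kappa$. The limits of $\ell(m_1)^2/\ell^2$ and $\ell(m_2)^2/\ell^2$ are $\alpha_0^2-4\kappa$ and $(1-\alpha_0)^2-4\kappa$, and both lie in $[0,1]$. Hence $0\le\alpha_0\le1$, and if $\kappa\ge0$ then $2\sqrt\kappa\le\min(\alpha_0,1-\alpha_0)$.

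Since $\ell\to0$, we can choose the twists so that $\beta$ and $\gamma$ stay bounded and $\beta+\gamma$ tends to a prescribed limit. This limit is arbitrary if $\kappa<0$. If $\kappa\ge0$, it can be any number of the sign of $\beta$ with absolute value at least $2\sqrt\kappa$. In both cases we can arrange that $w=\alpha+\beta+\gamma$ tends to $0$ or to $1$.

The field $\log\rho_n(m_1)-w\log\rho_n(c)$ has coefficients $O(\ell)$ and vanishes at $z=1$. So it is $O(\ell)$ at every point of the geodesic from $i$ to $1$, in particular at $y_n$. Thus $\rho_n(m_1)$ tends to the identity or to the limit of $\rho_n(c)$.
\end{proof}

\section{Degenerations of minimal area}\label{degen}

We consider piecewise smooth $\rho$-equivariant maps from the universal cover of $\Si$ to $\HH$. Area and energy are computed on a fundamental domain. The signed area of such a map is $2\pi e$. Let $2\pi\mathcal A$ be the infimum of the unsigned areas.

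Energy is at least area. Conversely, the energy of a map $f$ for the conformal class of $f^*g_{\HH}+\epsilon g_0$, with $g_0$ a fixed metric, tends to the area of $f$ as $\epsilon\to0$. Harmonic maps exist for $\rho$ and minimize energy \cite{Do}. So $2\pi\mathcal A$ is also the infimum of the energies of harmonic maps, over all complex structures.

A \emph{finite structure} on a subsurface $S$ consists of a complex structure of finite type on its interior and a nonconstant equivariant developing map to $\HH$. This map is holomorphic or antiholomorphic, and we call the structure \emph{positive} or \emph{negative} accordingly. We require each puncture to be of one of two kinds. At a \emph{cusp}, the pulled back metric is a standard hyperbolic cusp. At a \emph{marked point}, the holonomy is trivial and the map extends. Let $2\pi a(S)$ be the area. By Gauss--Bonnet,
\begin{equation}\label{gb}
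|\chi(S)|=a(S)+d(S),
\end{equation}
where $d(S)$ is the number of marked points plus the total branching order on the surface with these points filled in.

A \emph{degeneration} is a sequence $\rho_n$ together with a possibly empty system of disjoint curves that cuts $\Si$ into pieces of two kinds. A piece is either a small pair of pants, or it is \emph{thick}: it is given a finite structure, and $\rho_n$ converges on it to the holonomy of that structure. Sums below run over the thick pieces.

\begin{lem}\label{assemble}
Every degeneration satisfies $\sum a(S)\ge\mathcal A$ and $\sum\pm a(S)=e$, where the signs are those of the pieces. If some curve is a positive cusp on one side and a negative cusp on the other, then $\sum a(S)>\mathcal A$.
\end{lem}

\begin{proof}
Truncate each thick piece along curves whose developed length is at most $\epsilon$. On the remaining compact core, approximate the developing map in $C^1$ by $\rho_n$-equivariant maps. On small pants use nearly constant maps. Join each boundary loop to the axis of its holonomy by orthogonal projection, which sweeps out an area at most the length of the loop. Then join the two sides within the axis, which costs no area. Letting $n\to\infty$ and then $\epsilon\to0$ proves the first two assertions.

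For the last one, truncate the two cusps along horocycles of a fixed small length $\delta$. This removes area $2\delta$. We may arrange that the approximating maps send these boundaries to curves of length $\delta$ equidistant from the axis. As the two signs are opposite, both curves lie on the same side of the axis. So they coincide, and can be joined by an annulus of area zero.
\end{proof}

We call a degeneration \emph{minimal} if $\sum a(S)=\mathcal A$.

\begin{lem}\label{limit}
Let $X_n$ be complex structures of finite type on the interior of a subsurface $S$. Let $f_n$ be harmonic maps of bounded energy, equivariant under representations in which no simple closed curve is elliptic. We allow $f_n$ to be undefined on neighborhoods of the punctures whose Poincar\'e area tends to $0$.

After re-marking, $S$ can be cut into pieces on each of which $X_n$ converges, and $f_n$, composed with isometries, converges to an equivariant harmonic map $f$. At least one cut is made if $X_n$ diverges in moduli space. The sum of the energies of the limits is at most the lower limit of the energies of $f_n$. If $f$ is conformal, then either its holonomy is trivial or it defines a finite structure.
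\end{lem}

\begin{proof}
All but the last assertion follow from Deligne--Mumford compactness and the interior gradient estimate for harmonic maps into $\HH$, as in \cite{SY}.

A conformal harmonic map is constant, holomorphic or antiholomorphic. In the limit representation no simple closed curve is elliptic. If $f$ is constant, the representation fixes a point, and so it is trivial.

Suppose that $f$ is holomorphic and nonconstant. Finite energy implies that the holonomy at a puncture has translation length zero, so it is trivial or parabolic. If it is trivial, $f$ extends by Riemann's theorem. If it is $z\mapsto z\pm1$, then $\exp(2\pi if)$ is bounded and single valued, with winding number $\pm1$. It therefore has a simple zero at the puncture, which is a cusp. The antiholomorphic case is the same.
\end{proof}

Minimal degenerations exist. To see this, apply Lemma \ref{limit} to harmonic maps whose energies tend to $2\pi\mathcal A$. Each limit is conformal, since otherwise a change of complex structure in a disc would lower the energy of $f_n$ by an amount independent of $n$. Cut the pieces with trivial holonomy into pairs of pants. The resulting degeneration has $\sum a(S)\le\mathcal A$, and so it is minimal by Lemma \ref{assemble}.

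\section{Turning a marked point into a cusp}\label{push}

\begin{prop}\label{convert}
In a minimal degeneration, let $R$ be a connected union of thick pieces of the same sign, glued along curves that are cusps on both sides. Suppose that exactly one boundary curve $m$ of $R$ is a marked point, and that a small pair of pants lies on the other side of each of the other boundary curves. Then we can re-mark and recut $R$ to get a minimal degeneration in which, on the side of $R$, the curve $m$ is a cusp of a thick piece of the same sign.
\end{prop}

We may assume that the sign is positive. Fix a small $\delta>0$. The proof deforms a branched hyperbolic structure whose holonomy is $\rho_n$ itself, and it uses that $\ell(m)>0$ for each $n$.

\subsection{Levels}
Consider complete, positively oriented hyperbolic structures on the interior of $R$ with holonomy $\rho_n$ and finitely many cone points, whose angles are multiples of $2\pi$. We require each end $c$ to be isometric to an end of the cylinder $\HH/\langle\rho_n(c)\rangle$.

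Let $\sigma$ be the signed distance from the core of this cylinder, increasing towards the end, and put $U_c(s)=\{\sigma>s\}$. The circle $\sigma=s$ has length $\ell(c)\cosh s$, which we call its \emph{girth}. The \emph{level} $\lambda_c$ is the infimum of the numbers $s$ for which the inclusion of the end extends to a local isometry from $U_c(s)$ to the complement of the cone points.

A \emph{contact} of $c$ is a point of the circle $\sigma=\lambda_c$ that maps to a cone point. Its \emph{normal} is the gradient of $\sigma$, viewed as a unit vector at the developed position of that cone point. So the normals of different contacts at one cone point can be compared.

A loop of length $r\le1$ is a product of conjugates of simple loops of total length $r$, and none of these has elliptic holonomy. Hence:
\begin{equation}\label{loops}
\text{the holonomy of a loop of length $r\le1$ is $I+O(r)$ at its base point.}
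\end{equation}
Suppose that the girth $r$ at the level $\lambda_c$ is at most $\delta$. By \eqref{loops}, the normals of two contacts of $c$ at the same cone point make an angle $O(r)$.

Moreover $U_c(\lambda_c)$ is embedded. Otherwise, as $s$ decreases, $U_c(s)$ would first touch itself at a regular point, with opposite normals. For $s>0$ this is impossible because $U_c(s)$ is concave. For $s\le0$ it is impossible by \eqref{loops}.

\subsection{The initial structure}
Move the marked point $q$ off the branch points. Truncate each cusp of each piece of $R$ along a geodesic loop whose vertex is on the horocycle of length $2\delta$. Triangulate what remains by geodesic triangles, with $q$ and the branch points among the vertices, and with acute angles at $q$.

Keep the developed position of one lift of each vertex, and extend by $\rho_n$. For large $n$ the triangles remain positively oriented, but they no longer close up around $q$. If $x$ is the position of $q$, then one edge $[y,x]$, which we are free to choose, has a second copy $[y,\rho_n(m)x]$. Choose the edge so that the triangle between the two copies is positively oriented, and insert this triangle.

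Every boundary curve is now a geodesic loop, and it develops to an embedded broken line. Along a boundary curve of $R$, attach the quotient of the outer side of this line. Along an interior curve the two lines lie on opposite sides of the axis, and we attach the quotient of the strip between them.

This gives a complete structure with one new cone point, of angle $4\pi$, at $q$. Its levels satisfy $\lambda_m\le s_0$, and $\lambda_c\le s_c$ for $c\ne m$, where
\begin{equation}\label{initial}
s_0\ge0,\qquad \ell(m)e^{s_0}\to0,\qquad s_c<0,\qquad \ell(c)\cosh s_c=\delta .
\end{equation}

\subsection{Lowering the level of $m$}
Put $s(t)=s_0-t$ and $r(t)=\ell(m)\cosh s(t)$. Let $T>s_0$ be the time at which $r(T)=\delta$. Let $\theta(t)=\int_0^t(1+r)$, so that $\theta(t)=t+O(1)$ on $[0,T]$. A \emph{state at time $t$} is a complete structure with
\[
\lambda_m\le s(t),\qquad \lambda_c\le\min\big(-2,\ s_c+\theta(t)\big)\quad(c\ne m).
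\]
The initial structure is a state at time $0$. A state $Y'$ at time $t+\tau$ is a \emph{successor} of a state $Y$ at time $t$ if it is obtained by altering $Y$ only within distance $2\tau$ of its cone points. This relation is transitive.

\begin{lem}\label{step}
For large $n$, every state at a time $t<T$ has a successor at a later time.
\end{lem}

\begin{proof}
If $\lambda_m<s(t)$, we keep the structure. Otherwise, at each cone point that carries a contact of $m$, choose the normal $v$ of one such contact. A disc around the cone point is a cyclic branched cover of a hyperbolic disc. Move its branch value in the direction $-v$ through the distance $\theta(t+\tau)-\theta(t)$, where $\tau$ is small.

After this move, a level is at most the largest new value of $\sigma$ at its former contacts, unless it has decreased by more than any amount that matters here. At each contact of $m$, the function $\sigma$ decreases at the rate $(1+r)\cos O(r)>1$. The other levels increase by at most the distance moved. At a contact whose normal makes an angle less than $\pi/3$ with $v$, the function $\sigma$ decreases.

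We therefore obtain a successor, unless the following happens: some $c\ne m$ has $\lambda_c=-2$, and has a contact at one of these cone points $p$ whose normal makes an angle $\vartheta\ge\pi/3$ with $v$. Suppose that this happens for infinitely many $n$. Write $s=s(t)$ and $r=r(t)$. Since $s_c+\theta(t)\ge-2$, the estimates \eqref{initial} give
\begin{equation}\label{ratio}
\ell(m)e^{s}=o(\ell(c)).
\end{equation}

Follow the two normals from $p$ into the ends $m$ and $c$. We claim that these two rays can meet only at a point $p'$ within distance $4\ell(c)$ of $p$ along both. The first ray cannot enter the funnel $U_c(0)$, since it could not leave again. So the circle of $U_c(-2)$ through $p'$ has length less than $4\ell(c)$. If $p'$ were farther than $4\ell(c)$ along the first ray, this circle would lie in the annulus $U_m(s)$, which is impossible. The distance along the second ray is no greater than along the first, because $U_c(-2)$ contains no cone point.

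After deleting a loop of length $o(1)$, the rays thus form a simple arc from $m$ to $c$. This arc determines a pair of pants $Z\subset R$. By \eqref{loops}, the deletion changes the relative position of the two axes only by $o(1)$. The generators $m$ and $c$ of $\pi_1(Z)$ move the position of $p$ by $O(r)$ and $O(\ell(c))$.

We claim that $r=O(\ell(c))$. If $s\ge-2$, this follows from \eqref{ratio}. Suppose that $s<-2$. Half the trace of the third boundary curve of $Z$ is
\[
\cosh\tfrac{\ell(m)}2\cosh\tfrac{\ell(c)}2+\sinh\tfrac{\ell(m)}2\sinh\tfrac{\ell(c)}2\,
\big(\cos\vartheta\cosh s\cosh s'-\sinh s\sinh s'\big),
\]
where $s'=-2$, up to errors $o(1)$ in $s$, $s'$ and $\vartheta$. This number is close to $1$ and the curve is hyperbolic, so it exceeds $1$. The bracket is less than $-\frac13\cosh s\cosh s'$. Hence
\[
r\,\ell(c)=O\big(\ell(m)^2+\ell(c)^2\big).
\]
By \eqref{ratio}, $\ell(m)^2=\ell(m)e^{s}\cdot\ell(m)e^{-s}=o(r\,\ell(c))$. The claim follows.

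So, after re-marking $R$, the curve $c$ dominates $Z$. A small pair of pants lies on the other side of $c$. This contradicts Lemma \ref{dominate}(b).
\end{proof}

\begin{lem}\label{complete}
For large $n$ there is a state at time $T$ with the same total branching order as the initial one.
\end{lem}

\begin{proof}
Fix $n$. Starting from the initial state, let $Y_{i+1}$ be a successor of $Y_i$ whose time $t_{i+1}\le T$ is within $1/i$ of the supremum of the possible times. Let $t_i\to t_\infty$. It suffices to find a state at time $t_\infty$ that is a successor of every $Y_i$. Indeed, such a state has no later successor, so $t_\infty=T$ by Lemma \ref{step}. We may assume that the $t_i$ are strictly increasing.

Let $N_i$ be the neighborhood of radius $3(t_\infty-t_i)$ of the cone points of $Y_i$, with the radius perturbed slightly so that $\partial N_i$ is a union of simple curves. All later alterations take place in the interior of $N_i$, and these regions are nested. The curves in the $\partial N_i$ are therefore disjoint, and they fall into finitely many isotopy classes.

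Their lengths tend to $0$, whereas each essential class has positive translation length. So for large $i$ they all bound discs. Since $R$ has an end, $N_i$ lies in a union of such discs. In the later structures these discs carry holomorphic maps to $\HH$, with a fixed restriction to an annulus along the boundary. By Montel's theorem a subsequence converges. The inequalities on the levels pass to the limit, which is the required state. Finally, the total branching order does not change under alterations with fixed holonomy and fixed ends, by Gauss--Bonnet.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convert}]
Take the states at time $T$. All their levels are negative, so we can cut off the funnels $U_c(0)$. By Gauss--Bonnet, what remains has area $2\pi\sum_{S\subset R}a(S)$.

Each boundary geodesic has a collar whose modulus tends to infinity. Cap the boundary conformally with punctured discs, and apply Lemma \ref{limit} to the developing maps. Together with the pieces outside $R$, this gives a degeneration whose thick pieces in $R$ are positive. By Lemma \ref{assemble} it is minimal, and no area is lost in the limit.

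Consider the part of $U_m(s(T))$ where $\sigma<0$ and the girth is between $\delta/4$ and $\delta/2$. Its area is bounded below, so it does not escape into the thin parts. Its circles are homotopic to $m$, and they have bounded Poincar\'e length because they lie in an annulus of definite modulus around them. So they converge to loops around the puncture $m$ of a thick piece. Their holonomy moves their points by an amount comparable to $\delta$. Thus the limit holonomy of $m$ is nontrivial, and $m$ is a cusp.
\end{proof}

\section{Proof of Theorem \ref{bowditch}}\label{proof}

Among the minimal degenerations with the largest number of curves, fix one with the fewest marked points.

\begin{lem}\label{bound}
This degeneration has no marked points. If a thick piece $S$ has genus $h$ and $\nu$ punctures, then $d(S)=0$ when $h=0$, $d(S)\le h-1$ when $h,\nu\ge1$, and $d(S)\le h-2$ when $\nu=0$.
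\end{lem}

\begin{proof}
Consider all minimal degenerations with the same curves in which $S$ is thick and has the same area. Let $K$ be the set of their complex structures on $S$, in the moduli space $\mathcal M_{h,\nu}$.

The set $K$ is compact. Indeed, given a sequence of such degenerations, apply Lemma \ref{limit} to the developing maps of their thick pieces. A diagonal argument gives a new degeneration. By Lemma \ref{assemble} no piece loses area, and by our choice no new curve appears.

A marked point can be moved freely without changing the holonomy. By compactness of $K$, a piece with a marked point has no other puncture. Proposition \ref{convert} then applies with $R$ equal to that piece, and it removes the marked point without reducing the number of curves. This contradicts our choice, so there are no marked points.

Now take any point of $K$. Moving the branch points and the marked points gives a holomorphic family of finite structures with fixed holonomy, of dimension $d(S)$; see \cite{CDF}. This dimension is the same at all points of $K$, by \eqref{gb}. The members of the family lie in $K$. The family injects into Teichm\"uller space, because a harmonic map of finite energy and rank two is determined by its holonomy and the marked complex structure. The bounds now follow from Proposition \ref{compactset}.
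\end{proof}

Choose in each small pair of pants a boundary curve of greatest translation length. By Lemma \ref{dominate} and Lemma \ref{bound}, the other side of this curve is a cusp of a thick piece. We say that the pair of pants \emph{hangs} on that piece. In particular, there is at least one thick piece.

If $Z$ hangs on $S$, then by Lemma \ref{absorb} we can \emph{absorb} it. This gives a minimal degeneration in which $S\cup Z$ is a thick piece, carrying the structure of $S$ with one new marked point.

\begin{lem}\label{onepants}
At most one pair of pants hangs on each thick piece.
\end{lem}

\begin{proof}
Otherwise absorb two of them. The resulting piece has two marked points and a cusp. Take a four-holed sphere in it that has these three among its boundary curves. Its limit holonomy is generated by one parabolic element, and so it has conjugates arbitrarily close to the trivial representation. Thus this four-holed sphere is small, contradicting Lemma \ref{margulis}.
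\end{proof}

\begin{lem}\label{sign}
All thick pieces have the same sign.
\end{lem}

\begin{proof}
Give each small pair of pants the sign of the piece on which it hangs. If both signs occur, some curve $m$ has opposite signs on its two sides.

We modify the positive side so that $m$ becomes a positive cusp. If that side is a thick piece, there is nothing to do. Otherwise it is a pair of pants $Z$, which hangs on a positive piece $S$ by a curve other than $m$. Absorb $Z$. If $m$ is now a cusp, we are done.

If $m$ is the new marked point, let $R$ be the largest connected union of positive thick pieces that contains $S\cup Z$ and is glued along curves that are cusps on both sides. By Lemma \ref{assemble}, no positive cusp faces a negative cusp. So every boundary curve of $R$ other than $m$ faces a small pair of pants. Proposition \ref{convert} now makes $m$ a positive cusp.

Do the same on the negative side, starting from the original degeneration. The two modifications take place in subsurfaces with disjoint interiors, so they can be combined. In the resulting minimal degeneration, $m$ is a positive cusp on one side and a negative cusp on the other. This contradicts Lemma \ref{assemble}.
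\end{proof}

By Lemmas \ref{assemble} and \ref{sign}, $|e|=\sum a(S)$. If there are no curves, then \eqref{gb} and Lemma \ref{bound} give $|e|=2g-2-d(\Si)\ge g$.

Otherwise every thick piece has $\nu\ge1$. By Lemma \ref{bound}, $|\chi(S)|=2h-2+\nu\ge2d(S)+1$, and so $d(S)+1\le a(S)$ by \eqref{gb}. Adding Euler characteristics and using Lemma \ref{onepants}, we get
\[
2g-2\le\sum\big(|\chi(S)|+1\big)=\sum\big(a(S)+d(S)+1\big)\le2\sum a(S)=2|e| .
\]
In both cases $|e|\ge g-1$. This proves Theorem \ref{bowditch}, and with it Theorem \ref{ergodic}.

\section{The cases $g-1\le|e|\le2g-3$}\label{rest}

We do not prove Goldman's conjecture for these Euler numbers. Lemma \ref{sign} holds for every $e$. It shows that a faithful representation sending all simple closed curves to hyperbolic elements admits equivariant maps of area arbitrarily close to $2\pi|e|$.

Two configurations limit the final count. One is a closed branched hyperbolic surface with at most $g-2$ branch points whose deformations with fixed holonomy stay in a compact part of moduli space. The other is a degeneration in which many thick pieces each carry a hanging pair of pants. We do not know whether either of them can occur.

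\appendix

\section{Compact unions of complex families of curves}\label{diaz}

Diaz \cite{Di} proved that a complete subvariety of $\mathcal M_h$ has dimension at most $h-2$. We need the same bound for compact sets that are not algebraic. The proof follows \cite{Di} and \cite{Lo}, with the maximum principle in place of completeness.

\begin{prop}\label{compactset}
Let $K\subset\mathcal M_{h,\nu}$ be compact and nonempty. Suppose that each point of $K$ is the image of the center under an injective holomorphic map from the ball in $\C^d$ to Teichm\"uller space whose image projects into $K$. Then $d=0$ if $h=0$, $d\le h-1$ if $h,\nu\ge1$, and $d\le h-2$ if $\nu=0$.
\end{prop}

\begin{proof}
The space $\mathcal M_{0,\nu}$ is affine, so the case $h=0$ follows from the maximum principle. If $\nu=0$, the preimage of $K$ in $\mathcal M_{h,1}$ satisfies the hypothesis with $d+1$ in place of $d$. So we may assume that $h,\nu\ge1$. Suppose that $d\ge h$, and let $p$ be the first puncture.

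Let $E_j$ be the set of pairs $(X,f)$, up to isomorphism and scaling of $f$, of the following kind. The curve $X$ lies in $K$, and $f$ is a nonconstant meromorphic function on its compactification, of degree at most $h+1$, with $p$ as its only pole and with at most $j$ distinct zeros. By Riemann--Roch, $E_{h+1}\ne\emptyset$. Let $j\ge1$ be the least index with $E_j\ne\emptyset$.

We claim that $E_j$ is compact. Take a sequence $(X_i,f_i)$ in which $X_i\to X$ and the zeros converge, with constant multiplicities. If not all zeros tend to $p$, the limit is a nonconstant function. By minimality of $j$ it has $j$ distinct zeros, and so it lies in $E_j$ with the same multiplicities.

If all zeros tend to $p$, then after scaling $f_i\to1$ away from $p$. The differentials $df_i/f_i$ have $j+1$ simple poles and are exact outside a small disc around $p$. After rescaling they converge to a nonzero exact differential $dF$ on $X$, whose only pole is $p$, of order at most $j+1$. So $F$ has degree at most $j$. Since $h\ge1$, it has a finite critical value. Subtracting this value gives an element of $E_{j-1}$, a contradiction.

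Each point of $E_j$ lies on a nonconstant holomorphic curve in $E_j$. Indeed, let $X$ vary in its $d$-dimensional family and let the zeros $x_1,\dots,x_j$ vary freely, keeping their multiplicities $\mu_a$. The condition that $\sum\mu_a(x_a-p)$ be principal consists of $h$ equations, and $d+j-h\ge1$.

Counted with multiplicity, $f$ has $2h-1+j$ critical values other than $0$ and $\infty$. Scale $f$ so that their product is $1$. This determines $f$ up to a root of unity. Let $\Phi$ be the sum of the squared absolute values of the elementary symmetric functions of these critical values and of the values of $f$ at the other punctures. Then $\Phi$ is a continuous function on $E_j$.

Along a holomorphic curve through a maximum of $\Phi$, all of these holomorphic functions are constant. But by the Riemann existence theorem, only finitely many pairs $(X,f)$ have given critical values and given values at the punctures. This is a contradiction.
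\end{proof}

\begin{thebibliography}{MW2}

\bibitem[BFS]{BFS} M. Bobb, J. Farre, and P. Smillie, {\em The Torelli group and Euler class zero $\PSL$ representations}, arXiv:2610.40040.

\bibitem[Bo]{Bo} B.H. Bowditch, {\em Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. \textbf{77} (1998), 697--736.

\bibitem[CDF]{CDF} G. Calsamiglia, B. Deroin, and S. Francaviglia, {\em Branched projective structures with Fuchsian holonomy}, Geom. Topol. \textbf{18} (2014), 379--446.

\bibitem[DK]{DK} J. DeBlois and R.P. Kent IV, {\em Surface groups are frequently faithful}, Duke Math. J. \textbf{131} (2006), 351--362.

\bibitem[Di]{Di} S. Diaz, {\em A bound on the dimensions of complete subvarieties of $\mathcal M_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

\bibitem[Do]{Do} S.K. Donaldson, {\em Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. \textbf{55} (1987), 127--131.

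\bibitem[Go1]{Go1} W.M. Goldman, {\em Topological components of spaces of representations}, Invent. Math. \textbf{93} (1988), 557--607.

\bibitem[Go2]{Go2} W.M. Goldman, {\em Ergodic theory on moduli spaces}, Ann. of Math. \textbf{146} (1997), 475--507.

\bibitem[Go3]{Go3} W.M. Goldman, {\em The modular group action on real $SL(2)$-characters of a one-holed torus}, Geom. Topol. \textbf{7} (2003), 443--486.

\bibitem[Go4]{Go4} W.M. Goldman, {\em Mapping class group dynamics on surface group representations}, Proc. Sympos. Pure Math. \textbf{74} (2006), 189--214.

\bibitem[HL]{HL} N.-K. Ho and C.-C.M. Liu, {\em Connected components of the space of surface group representations}, Int. Math. Res. Not. (2003), no. 44, 2359--2372.

\bibitem[JR]{JR} V. Joshi and I. Ryu, {\em From Bowditch question to Goldman conjecture for type-preserving representations}, arXiv:2609.02065.

\bibitem[Li]{Li} J. Li, {\em The space of surface group representations}, Manuscripta Math. \textbf{78} (1993), 223--243.

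\bibitem[Lo]{Lo} E. Looijenga, {\em On the tautological ring of $\mathcal M_g$}, Invent. Math. \textbf{121} (1995), 411--419.

\bibitem[MW1]{MW1} J. March\'e and M. Wolff, {\em The modular action on $\mathrm{PSL}_2(\R)$-characters in genus 2}, Duke Math. J. \textbf{165} (2016), 371--412.

\bibitem[MW2]{MW2} J. March\'e and M. Wolff, {\em Six-point configurations in the hyperbolic plane and ergodicity of the mapping class group}, Groups Geom. Dyn. \textbf{13} (2019), 731--766.

\bibitem[PX]{PX} D. Pickrell and E.Z. Xia, {\em Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. \textbf{77} (2002), 339--362.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, {\em Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. \textbf{110} (1979), 127--142.

\bibitem[Ta]{Ta} S.P. Tan, {\em Branched $\C P^1$-structures on surfaces with prescribed real holonomy}, Math. Ann. \textbf{300} (1994), 649--667.

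\bibitem[Wa]{Wa} X. Wan, {\em Ergodicity of the mapping class group action on components with small nonzero Euler number}, arXiv:2611.34353.

\bibitem[Ya]{Ya} T. Yang, {\em On type-preserving representations of the four-punctured sphere group}, Geom. Topol. \textbf{20} (2016), 1213--1255.

\end{thebibliography}
\end{document}
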